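\documentclass[reqno,11pt]{amsart}

\usepackage{a4wide,amsmath,amssymb,mathtools,longtable}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Skew}{{\rm Skew}}
\newcommand{\Ds}{\nabla^{\rm s}}
\newcommand{\Da}{\nabla^{\rm a}}
\newcommand{\nablaAM}{\nabla_{\!\scriptscriptstyle\rm AM}}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{Step #1.}}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
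\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Diffusion tensors on the weighted Euclidean space]{Diffusion tensors on the weighted Euclidean space and Rademacher's theorem along semimartingales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weighted Euclidean space, decomposability bundle, Fokker--Planck equation, It\^o formula, second-order Sobolev space}
\subjclass[2020]{28A75, 26B05, 35Q84, 46E35, 60H05}

\begin{document}

\begin{abstract}
We prove that a non-negative matrix-valued measure on \(\R^n\) whose double divergence has order at most one is the symmetric part of a matrix of locally normal \(1\)-currents. Hence every Fokker--Planck equation, however rough and degenerate, diffuses only along the Alberti--Marchese distribution of its solution. We deduce Rademacher's theorem and It\^o's formula for Lipschitz functions of an arbitrary continuous semimartingale. Without the sign condition the result fails, and second-order Sobolev energies on the weighted Euclidean space cannot be recovered from curves.
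\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The subject of this paper is second-order calculus on \(\R^n\) weighted by an arbitrary Radon measure \(\mu\geq0\). The first-order theory is by now well understood, and it is governed by curves. G.\ Bouchitt\'e, G.\ Buttazzo, and P.\ Seppecher \cite{BBS97} associated a tangent distribution with \(\mu\) by using the vector fields whose divergence lies in \(L^2(\mu)\), while V.\ Zhikov \cite{Zhi00} obtained one by relaxing gradients of smooth functions. D.\ Lu\v{c}i\'c, E.\ Pasqualetto, and T.\ Rajala \cite{LPR} proved that both constructions yield the distribution \(T_\mu\) spanned by the velocities of the test plans of \cite{AGS14}. They also proved that \(T_\mu\) lies inside the distribution \(V_\mu\) of G.\ Alberti and A.\ Marchese \cite{AM16}, the largest one along which all Lipschitz functions are differentiable \(\mu\)-a.e.; see \cite{AAB26} for recent work on tangential calculus for Lipschitz functions. The presence of curves is explained by S.\ Smirnov's theorem \cite{Smi94}: a vector measure whose divergence is a measure, that is, a normal \(1\)-current, is a superposition of rectifiable curves.

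The authors of \cite{LPR} ask whether the second-order Sobolev spaces of G.\ Bouchitt\'e and I.\ Fragal\`a \cite{BF03} can also be described in the language of metric measure spaces. The objects dual to Hessians are the symmetric matrix-valued measures \(S\) which satisfy, locally,
\begin{equation}\label{eq:intro}
\bigg|\int D^2\psi:\d S\bigg|\leq C\,\|\psi\|_{C^1},\quad\text{ for every test function }\psi.
\end{equation}
They play at second order the part that normal currents play at first order, so the underlying question is whether they too are made of curves. We show that the answer is decided by a sign.
\medskip

Let us call \(S\) a \emph{diffusion tensor} if it is non-negative and satisfies \eqref{eq:intro}. Every non-negative solution \(\mu\) of a Fokker--Planck equation with diffusion matrix \(a\) gives a diffusion tensor \(a\mu\), and every continuous semimartingale gives one through its occupation measure. Our main result is Theorem \ref{thm:main}: a non-negative \(S\) is a diffusion tensor if and only if
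\[
\div(S+W)\ \text{ is a measure, for some skew-symmetric measure }W.
\]
Thus the second-order constraint is equivalent to a first-order one. No ellipticity and no regularity are assumed. As a consequence (Theorem \ref{thm:tangent}), for every Radon measure \(\mu\) it holds that
\begin{equation}\label{eq:intro2}
\im\frac{\d S}{\d\mu}(x)\subseteq V_\mu(x),\quad\text{ for }\mu\text{-a.e.\ }x\in\R^n.
\end{equation}

If the sign condition is dropped, nothing of this survives. In Theorem \ref{thm:signed} we construct a non-zero solution of \eqref{eq:intro} which is concentrated on a purely unrectifiable set. It gives a measure whose test plans are all trivial, but whose second-order Sobolev energy is not (Corollary \ref{cor:sobolev}). This answers the question of \cite{LPR} in the negative, as far as descriptions by test plans or weak upper gradients are concerned.

The closest earlier results known to us are the following:
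\begin{itemize}
\item If \(a\) is invertible, then \(\mu\ll\mathcal L^n\) by a theorem of V.\ Bogachev, N.\ Krylov, and M.\ R\"ockner \cite{BKR01}, and \eqref{eq:intro2} reduces to Rademacher's theorem. The structure theorems for PDE-constrained measures \cite{DPR16,ADHR19} also cover degenerate \(a\), and they give information on the polar vector, on the dimension, and on rectifiable parts. They do not use the sign, so by Theorem \ref{thm:signed} they cannot produce curves in general.
\item For uniformly elliptic, H\"older continuous, periodic coefficients, \(W\) is the matrix with which M.\ Avellaneda and F.-H.\ Lin \cite{AL89} put a non-divergence operator into divergence form. It is obtained from \(S\) by a singular integral, which is not bounded on measures.
\item If \(n=2\) and \(\div\div S=0\), then the cofactor matrix of \(S\) is the symmetric gradient of a monotone map. In this case our main result follows from the fact that monotone maps have locally bounded variation \cite{AA99}.
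\end{itemize}

The proof rests on a one-sided Korn inequality in \(L^\infty\) (Theorem \ref{thm:korn}): any smooth periodic vector field \(\Phi\) can be corrected by a periodic gradient in such a way that
\[
\Ds(\Phi+\nabla\psi)\geq-2n\,\|\Da\Phi\|_\infty\,I,
\]
where \(\Ds\) and \(\Da\) are the symmetric and the skew-symmetric part of the gradient. The correction is essentially the largest subsolution of a degenerate elliptic equation, and the constant is found by integrating a Jacobian determinant. Several ingredients are borrowed. The equation is a variant of the one satisfied by convex envelopes \cite{Obe07}, and its regularity is proved by a translation argument in the manner of \cite{BT76}. Integrating the determinant of an envelope is a familiar device in the study of Morse inequalities in complex geometry \cite{BD12,WN19}. The counterexample is an iterated lamination, in the tradition of Ornstein's non-inequality \cite{Orn62}.
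\medskip

Section \ref{s:appl} contains two applications:
\begin{itemize}
\item \textsc{Section \ref{ss:ito}}: Let \(X\) be any continuous semimartingale in \(\R^n\) and \(f\) any locally Lipschitz function. At almost every time, for the clock \(\tr\langle X\rangle\), the function \(f\) is differentiable at \(X_t\) in all the directions in which \(X\) diffuses. Moreover, \(f(X)\) is the stochastic integral of this derivative plus a process of zero quadratic variation; see Theorem \ref{thm:ito}. The earlier results of this kind known to us assume that \(n=1\) \cite{BY81,Low10}, or that \(f\) is more regular \cite{Fol81}, or that \(X\) is non-degenerate \cite{FP00,MN01} or a symmetric Markov process \cite{FOT11}.
\item \textsc{Section \ref{ss:convex}}: Every measure \(\mu\) has a distribution \(A_\mu\) which is to convex functions what \(V_\mu\) is to Lipschitz functions, and \(A_\mu\leq V_\mu\); see Theorem \ref{thm:alex}. In particular, there is a convex function whose second derivative is infinite at \(\mu\)-a.e.\ \(x\) in every direction outside \(V_\mu(x)\).
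\end{itemize}
Two questions remain open. Along \(A_\mu\) we control the lower density of the Hessian of a convex function, but we do not know whether a second-order Taylor expansion holds. We also do not know the correct growth of the constant \(2n\), and our method says nothing in infinite dimensions.

\section*{List of symbols}

\begin{center}
\begin{longtable}{p{2.8cm} p{11.2cm}}
\(\Sym\), \(\Sym^+\) & Symmetric, and non-negative symmetric, \(n\times n\) matrices.\\
\(\Skew\) & Skew-symmetric \(n\times n\) matrices.\\
\(\Ds\Phi\), \(\Da\Phi\) & Symmetric and skew-symmetric part of \(\nabla\Phi\).\\
\(\d S/\d\mu\) & Density of the absolutely continuous part of \(S\) with respect to \(\mu\).\\
\(V_\mu\), \(\nablaAM f\) & Alberti--Marchese distribution and gradient. See Theorem \ref{thm:AM}.\\
\(T_\mu\) & Tangent distribution. See Theorem \ref{thm:LPR}.\\
\({\rm E}^{(2)}_\mu\) & Relaxed second-order energy. See \eqref{eq:E2}.\\
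\(A_\mu\) & Alexandrov distribution. See Definition \ref{def:A}.
\end{longtable}
\end{center}

\section{Preliminaries}

\subsection{Matrix-valued measures}
We write \(A:B\coloneqq\sum_{i,j}A_{ij}B_{ij}\) and \(v\odot w\coloneqq\frac12(v\otimes w+w\otimes v)\), while \(\|A\|\) is the operator norm. If \(A,B\in\Sym^+\), then \(\im(A+B)=\im A+\im B\) and \(A:B\geq0\), with equality only if \(AB=0\). The gradient of a vector field is the matrix \(\nabla\Phi=(\partial_j\Phi_i)_{i,j}\).

Radon measures, whether scalar or vector-valued, are only required to be locally finite. The divergence of a matrix-valued measure \(T\) is taken row by row, so that \(\div T=g\) means
\[
\int\nabla\Phi:\d T=-\int\Phi\cdot\d g,\quad\text{ for every }\Phi\in C^\infty_c(\R^n,\R^n).
\]

\subsection{First-order calculus on weighted \(\R^n\)}
A \textbf{distribution} is a Borel map from \(\R^n\) to the set of its linear subspaces. Given a Radon measure \(\mu\geq0\), we write \(V\leq V'\) if \(V(x)\subseteq V'(x)\) for \(\mu\)-a.e.\ \(x\). A function is \textbf{differentiable at \(x\) along} a subspace \(V\) if its restriction to \(x+V\) is differentiable at \(x\). A Borel set is \textbf{purely unrectifiable} if it meets every Lipschitz curve in an \(\mathcal H^1\)-null set.

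\begin{theorem}[{\cite[Theorem 1.1 and Proposition 2.9]{AM16}}]\label{thm:AM}
For every Radon measure \(\mu\geq0\) on \(\R^n\) there is a distribution \(V_\mu\) with the following properties:
\begin{itemize}
\item[\(\rm i)\)] Every Lipschitz function \(f\) is differentiable along \(V_\mu(x)\) at \(\mu\)-a.e.\ \(x\). Its gradient along this subspace is denoted by \(\nablaAM f(x)\in V_\mu(x)\).
\item[\(\rm ii)\)] Some Lipschitz function \(f_0\) has, at \(\mu\)-a.e.\ \(x\), no derivative in any direction \(v\notin V_\mu(x)\).
\item[\(\rm iii)\)] \(V_\mu=\{0\}\) holds \(\mu\)-a.e.\ on every purely unrectifiable set.
\end{itemize}
\end{theorem}

For measures of infinite mass see also \cite[Section 2.1]{LPR}. Items i) and ii) imply that
\begin{equation}\label{eq:locality}
\mu\ll\nu\quad\Longrightarrow\quad V_\mu=V_\nu\ \text{ holds }\mu\text{-a.e.}
\end{equation}

\begin{theorem}[\cite{DPR16}]\label{thm:DPR}
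If \(V_\mu=\R^n\) holds \(\mu\)-a.e., then \(\mu\ll\mathcal L^n\).
\end{theorem}

A \textbf{test plan} for \(\mu\) is a probability measure on absolutely continuous curves \(\gamma\colon[0,1]\to\R^n\) such that \(\int_0^1|\dot\gamma_t|^2\,\d t\) has finite mean and the law of \(\gamma_t\) is at most \(C\mu\), with \(C\) independent of \(t\). The Sobolev space \(W^{1,2}(\R^n,\mu)\) and the minimal weak upper gradient \(|D_\mu f|\) are defined by requiring the upper gradient inequality along almost every curve of every test plan.

\begin{theorem}[{\cite[Theorem 2.16 and Corollary 2.17]{LPR}}]\label{thm:LPR}
Let \(T_\mu\) be the smallest distribution such that, for every test plan, \(\dot\gamma_t\in T_\mu(\gamma_t)\) for a.e.\ \((\gamma,t)\). Then \(T_\mu\) is also the smallest distribution containing \(\mu\)-a.e.\ every vector field \(v\in L^2(\mu)\) with \(\div(v\mu)=h\mu\) for some \(h\in L^2(\mu)\). Moreover, \(T_\mu\leq V_\mu\).
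\end{theorem}

\subsection{Diffusion tensors}

\begin{definition}[Diffusion tensor]\label{def:diff}
A \textbf{diffusion tensor} is a \(\Sym^+\)-valued Radon measure \(S\) on \(\R^n\) such that for every compact set \(K\) there is a constant \(C_K\) with
\begin{equation}\label{eq:diff}
\bigg|\int D^2\psi:\d S\bigg|\leq C_K\|\psi\|_{C^1},\quad\text{ for every }\psi\in C^\infty(\R^n)\text{ with }\spt\psi\subseteq K.
\end{equation}
\end{definition}

\begin{lemma}[Localisation]\label{lem:cutoff}
Let \(\chi\in C^\infty_c(\R^n)\) be non-negative, with support in a ball \(B\). Let \(S\) be a \(\Sym^+\)-valued Radon measure satisfying \eqref{eq:diff} for \(K=\spt\chi\). Then there is \(C>0\) with
\begin{equation}\label{eq:cutoff}
\bigg|\int\chi\,D^2\psi:\d S\bigg|\leq C\|\psi\|_{C^1(B)},\quad\text{ for every }\psi\in C^\infty(\R^n).
\end{equation}
In particular, \(\chi S\) is a diffusion tensor.
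\end{lemma}
\begin{proof}
Integrate the identity \(\chi D^2\psi=D^2(\chi\psi)-2\nabla\chi\odot\nabla\psi-\ps i D^2\chi\) against \(S\).
\end{proof}

\begin{example}[Fokker--Planck equations]\label{ex:FP}{\rm
Let \(\mu\geq0\) be a Radon measure on an open set \(\Omega\subseteq\R^n\). Let \(a,b,c\in L^1_{loc}(\mu)\) take values in \(\Sym^+\), \(\R^n\), and \(\R\), respectively, and suppose that
\begin{equation}\label{eq:FP}
\int\big(a:D^2\psi+b\cdot\nabla\psi+c\,\psi\big)\,\d\mu=0,\quad\text{ for every }\psi\in C^\infty_c(\Omega).
\end{equation}
Then \(\chi a\mu\) is a diffusion tensor for every non-negative \(\chi\in C^\infty_c(\Omega)\). Since \(a\) may be degenerate, parabolic equations are included by treating time as one of the coordinates.
\fr}\end{example}

\section{Characterisation of diffusion tensors}

\subsection{A one-sided Korn inequality}
Here `periodic' means \(\Z^n\)-periodic. The following estimate is the core of the paper.

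\begin{theorem}[One-sided Korn inequality]\label{thm:korn}
Let \(\Phi\in C^\infty(\R^n,\R^n)\) be periodic, and let \(\beta>0\) satisfy \(\|\Da\Phi\|\leq\beta\) on \(\R^n\). Then there is a periodic function \(\psi\in C^\infty(\R^n)\) such that
\begin{equation}\label{eq:korn}
D^2\psi+\Ds\Phi\geq-2n\beta\,I\quad\text{ on }\R^n.
\end{equation}
Moreover, \(|\partial_i\psi|\leq2n\beta+2\|\Phi\|_\infty\) for every \(i=1,\ldots,n\).
\end{theorem}
\begin{proof}
By homogeneity we may assume \(\beta=1\). Write \(E\coloneqq\Ds\Phi\) and \(B\coloneqq\Da\Phi\). Choose \(K,K'>0\) with
\[
\|E(x)\|\leq K,\quad\|E(x+z)+E(x-z)-2E(x)\|\leq2K'|z|^2,\quad\text{ for every }x,z\in\R^n.
\]
These two constants will not appear in the final estimate. Fix \(\eps>0\).

\step{1} We construct an envelope. Call a continuous function \(u\) on an open set a \emph{subsolution} if, on every open segment \(t\mapsto x+te\) in its domain with \(|e|=1\), the function \(g(t)\coloneqq u(x+te)\) satisfies
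\begin{equation}\label{eq:sub}
g''(t)\geq\eps g(t)-e\cdot E(x+te)e,\quad\text{ in the weak sense.}
\end{equation}
This property is local and passes to uniform limits. It also passes to the maximum of two functions. Indeed, if \(g_0\) is a smooth function for which equality holds in \eqref{eq:sub}, then \eqref{eq:sub} says precisely that \((g-g_0)/\cosh(\sqrt\eps\,t)\) is a convex function of \(\tanh(\sqrt\eps\,t)\).

Let \(\mathcal F\) be the family of periodic subsolutions \(u\geq-K/\eps\). It contains the constant \(-K/\eps\). Every \(u\in\mathcal F\) satisfies \(u\leq K/\eps\), since otherwise \(g\) would be strictly convex near a maximum point of \(u\). Moreover, \(g''\geq-2K\) on every line. On the lines parallel to the axes \(g\) is \(1\)-periodic, so \(|g'|\leq2K\) there. Hence the elements of \(\mathcal F\) are equi-Lipschitz and
\begin{equation}\label{eq:osc}
\max u-\min u\leq2nK,\quad\text{ for every }u\in\mathcal F.
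\end{equation}
Thus \(\mathcal F\) is compact in the uniform topology. From now on, \(u\) is an element of \(\mathcal F\) that maximises \(\int_{[0,1]^n}u\). If \(v\) is any periodic subsolution, then \(\max\{u,v\}\in\mathcal F\), and therefore \(v\leq u\).

\step{2} We claim that \(\nabla u\) is Lipschitz. Given \(z\in\R^n\), set
\[
v\coloneqq\frac{u(\cdot+z)+u(\cdot-z)}2-\frac{K'|z|^2}\eps.
\]
By averaging \eqref{eq:sub} over two parallel lines and using the definition of \(K'\), we see that \(v\) is a periodic subsolution. Hence \(v\leq u\), which gives \(D^2u\leq2K'\eps^{-1}I\) in the weak sense. Since also \(D^2u\geq-2KI\), the claim follows.

\step{3} Let \(x_0\) be a point at which \(\nabla u\) is differentiable. By \eqref{eq:sub}, the matrix
\[
A\coloneqq D^2u+E-\eps uI
\]
is non-negative at \(x_0\). We claim that it is singular. Suppose instead that \(A(x_0)\geq3\eta I\) with \(\eta>0\). Let \(q\) be the second-order Taylor polynomial of \(u\) at \(x_0\), and set
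\[
q_r(x)\coloneqq q(x)+\eta\big(r^2/2-|x-x_0|^2\big).
\]
If \(r\) is small, then \(D^2q_r+E-\eps q_rI\geq0\) on \(B_{2r}(x_0)\), so that \(q_r\) is a subsolution there. Also, \(q_r<u\) on \(B_{2r}(x_0)\setminus B_r(x_0)\). Replacing \(u\) by \(\max\{u,q_r\}\) on \(B_{2r}(x_0)\), and likewise on the integer translates of this ball, we obtain a periodic subsolution that exceeds \(u\) at \(x_0\). This contradicts \textsc{Step 1}. Hence \(A\) is non-negative and singular almost everywhere.

\step{4} We now bound \(\eps u\) from below. Set \(s\coloneqq1-\eps\min u\) and \(\lambda\coloneqq s+\eps u\), so that \(1\leq\lambda\leq1+2nK\eps\) by \eqref{eq:osc}. The vector field \(\Psi\coloneqq\nabla u+\Phi\) is Lipschitz and periodic, and
\[
M\coloneqq\nabla\Psi+sI=A+\lambda I+B.
\]
Fix a point as in \textsc{Step 3}. The symmetric part of \(M\) is positive definite. Therefore \(\tr M>0\), \(\det M>0\), and \(y\cdot M^{-1}y>0\) for every \(y\neq0\). Take a unit vector \(\xi\in\ker A\) and put \(y\coloneqq M\xi=\lambda\xi+B\xi\). As \(B\xi\perp\xi\), we have \(|y|^2\leq\lambda^2+1\) and \(y\cdot M^{-1}y=y\cdot\xi=\lambda\). Computing the trace in an orthonormal basis that contains \(y/|y|\), we get
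\begin{equation}\label{eq:trace}
\tr M^{-1}\geq\frac\lambda{\lambda^2+1}\geq\frac1{2\lambda}\geq\frac1{2(1+2nK\eps)}.
\end{equation}
On the other hand, the determinant is a null Lagrangian, so that
\[
\int_{[0,1]^n}\det(\nabla\Psi+tI)\,\d x=t^n,\quad\text{ for every }t\in\R.
\]
This is classical for smooth periodic \(\Psi\), and it extends to Lipschitz ones by mollification. Differentiating at \(t=s\) and using \eqref{eq:trace}, we find
\[
ns^{n-1}=\int_{[0,1]^n}\det M\,\tr M^{-1}\,\d x\geq\frac{s^n}{2(1+2nK\eps)}.
\]
Since \(ns=\int_{[0,1]^n}\tr M>0\), it follows that \(s\leq2n(1+2nK\eps)\). For \(\eps\) small enough we thus have
\[
D^2u+E\geq\eps uI\geq(1-s)I\geq-\big(2n-\tfrac12\big)I,\quad\text{ almost everywhere.}
\]
As \(E\) is uniformly continuous, a sufficiently fine mollification \(\psi\) of \(u\) satisfies \eqref{eq:korn}.

Finally, \eqref{eq:korn} gives \(\partial_i(\partial_i\psi+\Phi_i)\geq-2n\beta\). By periodicity, \(\partial_i\psi+\Phi_i\) oscillates by at most \(2n\beta\) on each line parallel to the \(i\)-th axis. Since \(\partial_i\psi\) vanishes somewhere on every such line, the last assertion follows.
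\end{proof}

\subsection{Reduction to first order}
Our main theorem is the dual form of Theorem \ref{thm:korn}.

\begin{theorem}[Characterisation of diffusion tensors]\label{thm:main}
Let \(S\) be a \(\Sym^+\)-valued Radon measure on \(\R^n\). Then the following are equivalent:
\begin{itemize}
\item[\(\rm i)\)] \(S\) is a diffusion tensor.
\item[\(\rm ii)\)] There is a \(\Skew\)-valued Radon measure \(W\) such that \(\div(S+W)\) is a Radon measure.
\end{itemize}
\end{theorem}
\begin{proof}
If \(\div(S+W)=g\), then \(\int D^2\psi:\d S=\int D^2\psi:\d(S+W)=-\int\nabla\psi\cdot\d g\) for every \(\psi\in C^\infty_c(\R^n)\). Hence ii) implies i).

Conversely, assume i). Take a smooth partition of unity \((\chi_j)_j\) with \(\spt\chi_j\subseteq B_{1/8}(x_j)\), where the points \(x_j\) form a lattice. It suffices to find, for each \(\chi_jS\), a measure \(W_j\) as in ii) with support in \(B_{1/4}(x_j)\), for then \(W\coloneqq\sum_jW_j\) works for \(S\). By Lemma \ref{lem:cutoff} and a translation, we may thus assume that \(\spt S\subseteq B_{1/8}\) and that \(|\int D^2\psi:\d S|\leq C\|\psi\|_{C^1(B_{1/8})}\) for every smooth \(\psi\).

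Let \(\Phi\in C^\infty_c(B_{1/2},\R^n)\) be non-zero, and set \(\beta\coloneqq\|\Phi\|_\infty+\|\Da\Phi\|_\infty\). Apply Theorem \ref{thm:korn} to the periodic extension of \(\Phi\), normalising \(\psi(0)=0\). Then \(\|\psi\|_{C^1}\leq C_n\beta\). Since \(S\) is symmetric and non-negative, \eqref{eq:korn} yields
\begin{equation}\label{eq:dual}
\int\nabla\Phi:\d S\geq-2n\beta\,\tr S(\R^n)-\int D^2\psi:\d S\geq-C'\beta.
\end{equation}
The same holds for \(-\Phi\), so that
\[
\bigg|\int\nabla\Phi:\d S\bigg|\leq C'\big(\|\Phi\|_\infty+\|\Da\Phi\|_\infty\big).
\]
We now apply the Hahn--Banach and Riesz theorems to the subspace of \(C_0(B_{1/2},\R^n\times\Skew)\) made of the pairs \((\Phi,\Da\Phi)\). We obtain finite measures \(g\) and \(W'\) on \(B_{1/2}\), with values in \(\R^n\) and \(\Skew\), such that
\[
-\int\nabla\Phi:\d S=\int\Phi\cdot\d g+\int\Da\Phi:\d W',\quad\text{ for every }\Phi\in C^\infty_c(B_{1/2},\R^n).
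\]
This means that \(\div(S+W')=g\) in \(B_{1/2}\). Choose \(\eta\in C^\infty_c(B_{1/4})\) equal to \(1\) on \(B_{1/8}\), and set \(W\coloneqq\eta W'\). Then \(\div(S+W)=\eta g+(S+W')\nabla\eta\) is a measure on \(\R^n\).
\end{proof}

\begin{remark}{\rm
Suppose that \(S\geq0\) is a measure on the torus \(\R^n/\Z^n\) with \(\div\div S=0\). Then the term containing \(\psi\) in \eqref{eq:dual} vanishes, and any \(\beta>\|\Da\Phi\|_\infty\) may be used. The same argument gives a \(\Skew\)-valued measure \(W\) with \(\div(S+W)=0\), whose total variation in the trace norm is at most \(2n\) times that of \(S\).
\fr}\end{remark}

\subsection{Diffusion tensors are tangent to curves}
We now show that, once the weight has been suitably enlarged, the directions of a diffusion tensor are spanned by velocities of test plans.

\begin{theorem}[Tangency]\label{thm:tangent}
Let \(S\) be a diffusion tensor and \(\mu\geq0\) a Radon measure on \(\R^n\). Then there is a Radon measure \(\nu\geq\mu\) such that
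\[
\im\frac{\d S}{\d\mu}(x)\subseteq T_\nu(x)\subseteq V_\mu(x),\quad\text{ for }\mu\text{-a.e.\ }x\in\R^n.
\]
\end{theorem}
\begin{proof}
Take \(W\) as in Theorem \ref{thm:main}, and set \(g\coloneqq\div(S+W)\) and \(\nu\coloneqq\mu+\tr S+|W|+|g|\). Write \(S=s\nu\) and \(S+W=\tau\nu\). The densities \(\tau\) and \(\d g/\d\nu\) are bounded. Hence, for every \(e\in\R^n\) and \(\chi\in C^\infty_c(\R^n)\), the vector field \(\chi\,\tau^{\top}e\) and its divergence with respect to \(\nu\) belong to \(L^2(\nu)\). By Theorem \ref{thm:LPR}, we have \(\im\tau^{\top}\subseteq T_\nu\) at \(\nu\)-a.e.\ point.

At such a point, let \(\xi\perp T_\nu\). Then \(\xi\cdot s\xi=\xi\cdot\tau^{\top}\xi=0\), and so \(s\xi=0\) because \(s\geq0\). Therefore \(\im s=(\ker s)^\perp\subseteq T_\nu\). At \(\mu\)-a.e.\ point \(\d S/\d\mu\) is a positive multiple of \(s\), which gives the first inclusion. The second one follows from \(T_\nu\leq V_\nu\) and \eqref{eq:locality}.
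\end{proof}

In view of Theorem \ref{thm:AM} and Example \ref{ex:FP}, we obtain at once:

\begin{corollary}[Rademacher's theorem for Fokker--Planck equations]\label{cor:FP}
Let \(\mu\geq0\) solve \eqref{eq:FP}. Then every Lipschitz function is differentiable along \(\im a(x)\) at \(\mu\)-a.e.\ \(x\). Moreover, \(a=0\) holds \(\mu\)-a.e.\ on every purely unrectifiable set.
\end{corollary}

The next consequence extends the absolute continuity theorem of \cite{BKR01} to Lipschitz images. Its analogue for symmetric Dirichlet forms is the energy image density property, which was derived from \cite{AM16,DPR16} in \cite{EM25}.

\begin{corollary}[Lipschitz images]
Let \(S\) be a diffusion tensor, \(\mu\) a finite measure, and \(F\colon\R^n\to\R^k\) a Lipschitz map. Suppose that, at \(\mu\)-a.e.\ point, the differential of \(F\) along \(\im(\d S/\d\mu)\) is onto \(\R^k\). Then \(F_*\mu\ll\mathcal L^k\).
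\end{corollary}
\begin{proof}
Let \(f_0\) be given by item ii) of Theorem \ref{thm:AM} for the measure \(F_*\mu\). At \(\mu\)-a.e.\ \(x\), both \(F\) and \(f_0\circ F\) are differentiable along \(\im(\d S/\d\mu)(x)\). For \(v\) in this subspace we have
\[
f_0\big(F(x)+t\,\partial_vF(x)\big)=f_0\big(F(x+tv)\big)+o(t),
\]
because \(f_0\) is Lipschitz. Thus \(f_0\) has a derivative at \(F(x)\) in every direction. Hence \(V_{F_*\mu}=\R^k\) holds \(F_*\mu\)-a.e., and Theorem \ref{thm:DPR} applies.
\end{proof}

\subsection{The role of the sign}
The following example shows that the implication from i) to ii) in Theorem \ref{thm:main}, as well as Theorem \ref{thm:tangent}, fails for signed tensors. It is planar, and it can be placed in any \(\R^n\) with \(n\geq2\).

\begin{theorem}[A purely unrectifiable signed tensor]\label{thm:signed}
There is a finite, compactly supported, \(\Sym\)-valued measure \(S\) on \(\R^2\), concentrated on a purely unrectifiable set, such that
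\begin{equation}\label{eq:signed}
\int D^2\psi:\d S=\psi(e_1)+\psi(-e_1)-2\psi(0),\quad\text{ for every }\psi\in C^\infty(\R^2).
\end{equation}
\end{theorem}
\begin{proof}
All measures in this proof are supported in the closure of \(\Omega\coloneqq B_3\). We denote the total variation by \(\|\cdot\|_1\), and we write \(S\sim S'\) if \(\div\div(S-S')=0\). In the first two steps \(v_1,v_2\) is a basis of \(\R^2\), with coordinates \(y_1,y_2\) and derivatives \(\partial_1,\partial_2\). Thus \(\div\div(g\,v_i\odot v_j)=\partial_i\partial_jg\).

\step{1} Let \(g\in C^\infty_c(\Omega)\). Let \(\rho\geq0\) be a smooth \(1\)-periodic function with mean \(1\), and let \(\sigma\) be a periodic primitive of \(\rho-1\). Given \(N\geq1\), set \(\tilde g\coloneqq g\,\rho(Ny_1)\) and \(\theta\coloneqq\sigma(Ny_1)/N\). Then \(\tilde g-g=g\,\partial_1\theta\) and \(\partial_2\theta=0\), whence
\[
\partial_1\partial_2(\tilde g-g)=\partial_1^2(\theta\,\partial_2g)-\partial_1\partial_2(\theta\,\partial_1g).
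\]
In other words,
\[
g\,v_1\odot v_2\sim\tilde g\,v_1\odot v_2+R,\quad\text{ where }R\coloneqq\theta\,\partial_1g\,v_1\odot v_2-\theta\,\partial_2g\,v_1\otimes v_1.
\]
As \(N\to\infty\), we have \(\|R\|_1\to0\) and \(\|\tilde g\|_1\to\|g\|_1\). The same holds with \(y_1\) and \(y_2\) exchanged.

\step{2} Fix \(\eta>0\). Starting from \(g_0\coloneqq g\), apply \textsc{Step 1} repeatedly, alternating between \(y_1\) and \(y_2\). At stage \(k\), take \(\rho\) supported in \([0,1/k]+\Z\), and take \(N\) so large that the new function \(g_k\) and the error \(R_k\) satisfy \(\|g_k\|_1\leq\|g_{k-1}\|_1+2^{-k}\eta\) and \(\|R_k\|_1\leq2^{-k}\eta\). Let \(\lambda\) be a weak\(^*\) limit point of \((g_k\mathcal L^2)_k\), and let \(R\coloneqq\sum_kR_k\in L^1(\Omega,\Sym)\). Then
\[
g\,v_1\odot v_2\sim\lambda\,v_1\odot v_2+R,\qquad\|\lambda\|_1\leq\|g\|_1+\eta,\qquad\|R\|_1\leq\eta.
\]
The supports of the functions \(g_k\) decrease, and \(\lambda\) is supported in their intersection \(\Sigma\). The image of \(\spt g_k\) under the coordinate used at stage \(k\) has length \(O(1/k)\). Hence \(y_1(\Sigma)\) and \(y_2(\Sigma)\) are both null. For any Lipschitz curve \(\gamma\) we then have \(\dot\gamma=0\) a.e.\ on \(\gamma^{-1}(\Sigma)\), so \(\Sigma\) is purely unrectifiable.

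\step{3} The matrices \(e_1\odot e_2\), \(e_1\odot(e_1+e_2)\), and \(e_2\odot(e_1+e_2)\) form a basis of \(\Sym\). Given \(F\in L^1(\Omega,\Sym)\), approximate its three components by test functions and apply \textsc{Step 2} to each of them. We obtain a measure \(S_1\), concentrated on a purely unrectifiable set, and a field \(F_1\in L^1(\Omega,\Sym)\) with
\[
F\sim S_1+F_1,\qquad\|S_1\|_1\leq C\|F\|_1,\qquad\|F_1\|_1\leq\tfrac12\|F\|_1,
\]
where \(C\) is an absolute constant. Repeat this with \(F_1\), and so on. The sum \(S\coloneqq\sum_jS_j\) is a finite measure concentrated on a purely unrectifiable set, and \(S\sim F\).

\step{4} It remains to find an integrable \(F\) with \(\div\div F=\delta_{e_1}+\delta_{-e_1}-2\delta_0\). Let \(\zeta\in C^\infty_c(B_1)\) be a radial probability density. Set \(\Gamma\coloneqq\frac1{2\pi}\log|\cdot|\) and \(G\coloneqq\Gamma-\Gamma*\zeta\). Then \(G\) is integrable, vanishes outside \(B_1\), and satisfies \(\Delta G=\delta_0-\zeta\). We can therefore take
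\[
F\coloneqq\big(G(\cdot-e_1)+G(\cdot+e_1)-2G\big)I+\bigg(\int_{-1}^1(1-|t|)\,\zeta(\cdot-te_1)\,\d t\bigg)e_1\otimes e_1.\qedhere
\]
\end{proof}

The basic second-order energy studied in \cite{BF03} is the relaxation
\begin{equation}\label{eq:E2}
{\rm E}^{(2)}_\mu(f)\coloneqq\inf\bigg\{\liminf_{k\to\infty}\int|D^2f_k|^2\,\d\mu\;\bigg|\;f_k\in C^\infty_c(\R^n),\ f_k\to f\text{ in }L^2(\mu)\bigg\}.
\end{equation}

\begin{corollary}[Second-order energies are not seen by curves]\label{cor:sobolev}
There is a finite measure \(\mu\) on \(\R^2\) with the following properties:
\begin{itemize}
\item[\(\rm i)\)] \(T_\mu=V_\mu=\{0\}\). Every test plan is concentrated on constant curves, and every \(f\in L^2(\mu)\) belongs to \(W^{1,2}(\R^2,\mu)\), with \(|D_\mu f|=0\).
\item[\(\rm ii)\)] There is \(c>0\) such that \({\rm E}^{(2)}_\mu(f)\geq c\,|f(e_1)+f(-e_1)-2f(0)|^2\) for every \(f\in L^2(\mu)\).
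\end{itemize}
\end{corollary}
\begin{proof}
Take \(S\) as in Theorem \ref{thm:signed} and set \(\mu\coloneqq|S|+\delta_{e_1}+\delta_{-e_1}+\delta_0\). This measure is concentrated on a purely unrectifiable set, so i) follows from Theorems \ref{thm:AM} and \ref{thm:LPR}. For smooth functions, \eqref{eq:signed} and H\"older's inequality give the bound in ii) with \(\int|D^2f|^2\,\d\mu\) on the left. The bound passes to the relaxation, because convergence in \(L^2(\mu)\) implies convergence at the atoms.
\end{proof}

\section{Some applications}\label{s:appl}

\subsection{Lipschitz functions of continuous semimartingales}\label{ss:ito}
We work on a filtered probability space satisfying the usual conditions. Let \(X=X_0+M+U\) be a continuous semimartingale with values in \(\R^n\), where \(M\) is its local martingale part and \(U\) its part of locally finite variation. Put \(Q\coloneqq\sum_i\langle M^i\rangle\). Choose a predictable \(\Sym^+\)-valued process \(\alpha\) with \(\tr\alpha=1\) and
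\[
\d\langle M^i,M^j\rangle_t=(\alpha_t)_{ij}\,\d Q_t.
\]
Thus \(\im\alpha_t\) is the space of directions in which \(X\) diffuses at time \(t\). Let \(\mathbf m\) be the measure on the predictable sets given by \(\mathbf m(\Lambda)\coloneqq\E\int_0^\infty\mathbf 1_\Lambda\,\d Q\).

A continuous process \(Z\) has \textbf{zero quadratic variation} if, for every \(T>0\), the sums \(\sum_i|Z_{t_{i+1}}-Z_{t_i}|^2\) tend to \(0\) in probability as the mesh of the deterministic partition \((t_i)_i\) of \([0,T]\) tends to \(0\).

\begin{theorem}[Rademacher's theorem and It\^o's formula]\label{thm:ito}
Let \(X\) be a continuous semimartingale in \(\R^n\), and let \(f\colon\R^n\to\R\) be locally Lipschitz. Then:
\begin{itemize}
\item[\(\rm i)\)] For every purely unrectifiable set \(P\), almost surely \(\int_0^\infty\mathbf 1_P(X_t)\,\d Q_t=0\).
\item[\(\rm ii)\)] \(\mathbf m\)-a.e., the function \(f\) is differentiable at \(X_t\) along \(\im\alpha_t\).
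\item[\(\rm iii)\)] If \(H_t\in\im\alpha_t\) is the gradient provided by \(\rm ii)\), then the process
\[
Z_t\coloneqq f(X_t)-f(X_0)-\int_0^tH_s\cdot\d M_s
\]
has zero quadratic variation.
\end{itemize}
\end{theorem}
\begin{proof}
All the statements are local. By stopping, and by restricting to the events \(\{|X_0|\leq R\}\), we may assume that \(X\) is constant after a fixed time and that \(X\), \(Q\), and the total variation of \(U\) are bounded. We may then also assume that \(f\) is \(L\)-Lipschitz on \(\R^n\).

\step{1} Define the finite measures
\[
S\coloneqq\E\int_0^\infty\alpha_t\,\delta_{X_t}\,\d Q_t,\qquad\mu\coloneqq\tr S=X_*\mathbf m.
\]
For \(\psi\in C^\infty_c(\R^n)\), the classical It\^o formula gives
\[
\frac12\int D^2\psi:\d S=\E\bigg[\psi(X_\infty)-\psi(X_0)-\int_0^\infty\nabla\psi(X_t)\cdot\d U_t\bigg],
\]
so \(S\) is a diffusion tensor. Let \(N(x)\) be the orthogonal projection onto \(V_\mu(x)^\perp\). By Theorem \ref{thm:tangent} we have \(\int N(X):\alpha\,\d\mathbf m=\int N:\d S=0\). The integrand is non-negative, and hence
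\begin{equation}\label{eq:Nalpha}
N(X_t)\,\alpha_t=0,\quad\text{ that is, }\quad\im\alpha_t\subseteq V_\mu(X_t),\quad\mathbf m\text{-a.e.}
\end{equation}
Items i) and ii) now follow from Theorem \ref{thm:AM}, where for i) we recall that \(\tr\alpha=1\). Let \(G\) be a Borel version of \(\nablaAM f\) with \(|G|\leq L\). Then \(H_t\) is the orthogonal projection of \(G(X_t)\) onto \(\im\alpha_t\). In particular, \(H\) has a bounded predictable version, and \(\int H\cdot\d M=\int G(X)\cdot\d M\).

\step{2} Fix \(\eps>0\). By the theorems of Lusin and Egorov, there is a compact set \(K\) with \(\mu(\R^n\setminus K)\leq\eps\) on which \(N\) and \(G\) are continuous and the differentiability of \(f\) along \(V_\mu\) is uniform. Comparing \(f(x+y)\) with \(f(x+y-N(x)y)\), we find a bounded non-decreasing function \(\varrho\), with \(\varrho(0+)=0\), such that
\begin{equation}\label{eq:taylor}
|f(x+y)-f(x)-G(x)\cdot y|\leq\varrho(|y|)\,|y|+L\,|N(x)y|,\quad\text{ for every }x\in K\text{ and }y\in\R^n.
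\end{equation}
Given a partition \((t_i)_i\) of \([0,T]\), consider the stopping times
\[
\sigma_i\coloneqq\min\big\{t_{i+1},\,\inf\{t\geq t_i:X_t\in K\}\big\}.
\]
For a process \(Y\), write \(\Delta_i^-Y\coloneqq Y_{\sigma_i}-Y_{t_i}\) and \(\Delta_i^+Y\coloneqq Y_{t_{i+1}}-Y_{\sigma_i}\). Either \(\sigma_i=t_{i+1}\) or \(X_{\sigma_i}\in K\). Thus the Lipschitz bound and \eqref{eq:taylor} give
\begin{align}
|\Delta_i^-Z|&\leq L|\Delta_i^-U|+L|\Delta_i^-M|+\bigg|\int_{t_i}^{\sigma_i}G(X_t)\cdot\d M_t\bigg|,\label{eq:minus}\\
\begin{split}
|\Delta_i^+Z|&\leq2L|\Delta_i^+U|+\varrho(|\Delta_i^+X|)\,|\Delta_i^+X|\\
&\qquad+L\,|N(X_{\sigma_i})\Delta_i^+M|+\bigg|\int_{\sigma_i}^{t_{i+1}}\big(G(X_{\sigma_i})-G(X_t)\big)\cdot\d M_t\bigg|.
\end{split}\label{eq:plus}
\end{align}
We square each term, sum over \(i\), and let the mesh tend to \(0\).

The terms containing \(U\) tend to \(0\), since \(U\) is continuous and has finite variation. The term containing \(\varrho\) tends to \(0\) in probability, since \(\max_i|\Delta_i^+X|\to0\) and \(\sum_i|\Delta_i^+X|^2\) is bounded in \(L^1\). On \([t_i,\sigma_i)\) the process \(X\) stays outside \(K\). Hence, by It\^o's isometry, each of the last two terms of \eqref{eq:minus} contributes at most \(L^2\mu(\R^n\setminus K)\leq L^2\eps\) in expectation.

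By It\^o's isometry and \eqref{eq:Nalpha}, the last two terms of \eqref{eq:plus} together contribute in expectation at most
\[
\E\sum_i\int_{\sigma_i}^{t_{i+1}}\Big(L^2\|N(X_{\sigma_i})-N(X_t)\|^2+|G(X_{\sigma_i})-G(X_t)|^2\Big)\,\d Q_t.
\]
The integrand is bounded by \(5L^2\). It tends to \(0\) whenever \(X_t\in K\), because \(N\) and \(G\) are continuous on \(K\). By dominated convergence, the upper limit of this expression is at most \(5L^2\eps\).

Therefore \(\sum_i|Z_{t_{i+1}}-Z_{t_i}|^2\) is bounded by the sum of a variable that tends to \(0\) in probability and a variable whose expectation has upper limit at most \(CL^2\eps\), with \(C\) an absolute constant. As \(\eps\) is arbitrary, iii) is proved.
\end{proof}

\begin{remark}{\rm
By item iii) and the Cauchy--Schwarz inequality, \(f(X)\) has quadratic variation \(\int H\cdot\alpha H\,\d Q\), and its covariation with any real continuous semimartingale \(Y\) is \(\int H\cdot\d\langle M,Y\rangle\). Hence the Stratonovich integral \(\int f(X)\circ\d Y\) exists, as the limit in probability of the trapezoidal sums, for every locally Lipschitz \(f\). If \(f(X)\) happens to be a semimartingale, then its martingale part is \(\int H\cdot\d M\). Locally Lipschitz functions \(f(t,x)\) are covered by applying the theorem to \((t,X_t)\).
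\fr}\end{remark}

\subsection{Second derivatives of convex functions}\label{ss:convex}
Fix a Radon measure \(\mu\geq0\) on \(\R^n\). We first collect the directions of all diffusion tensors into a single distribution.

\begin{lemma}\label{lem:max}
There is a diffusion tensor \(S_\mu\) such that \(\im(\d S/\d\mu)\subseteq\im(\d S_\mu/\d\mu)\) holds \(\mu\)-a.e.\ for every diffusion tensor \(S\).
\end{lemma}
\begin{proof}
Let \(\tilde\mu\) be a finite measure with the same null sets as \(\mu\). Put \(r(S)\coloneqq\int{\rm rank}(\d S/\d\mu)\,\d\tilde\mu\), and let \(r_*\) be the supremum of \(r\) over all diffusion tensors. By Lemma \ref{lem:cutoff}, there are compactly supported diffusion tensors \(S_k\) with \(r(S_k)\to r_*\). Choose \(c_k>0\) so small that the masses of the measures \(c_kS_k\), and their constants in \eqref{eq:cutoff}, are summable. Then \(S_\mu\coloneqq\sum_kc_kS_k\) is a diffusion tensor with \(r(S_\mu)=r_*\). For any diffusion tensor \(S\) we have \(r(S_\mu+S)=r(S_\mu)\), which gives the inclusion.
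\end{proof}

\begin{definition}[Alexandrov distribution]\label{def:A}
We set \(A_\mu\coloneqq\im(\d S_\mu/\d\mu)\).
\end{definition}

The Hessian \(D^2\phi\) of a convex function \(\phi\colon\R^n\to\R\) is a \(\Sym^+\)-valued Radon measure. We measure the second derivative of \(\phi\) at \(x\) in the direction \(v\) by the lower density
\[
\underline\partial^2_v\phi(x)\coloneqq\liminf_{r\searrow0}\frac{v\cdot D^2\phi(B_r(x))\,v}{\mathcal L^n(B_r(x))}.
\]

\begin{theorem}[Second-order counterpart of Theorem \ref{thm:AM}]\label{thm:alex}
The following hold:
\begin{itemize}
\item[\(\rm i)\)] For every convex \(\phi\) and \(\mu\)-a.e.\ \(x\), we have \(\underline\partial^2_v\phi(x)<+\infty\) for all \(v\in A_\mu(x)\).
\item[\(\rm ii)\)] There is a convex function \(\phi_0\) such that, for \(\mu\)-a.e.\ \(x\) and all \(v\notin A_\mu(x)\),
\[
\underline\partial^2_v\phi_0(x)=\lim_{t\to0}\frac{\phi_0(x+tv)+\phi_0(x-tv)-2\phi_0(x)}{t^2}=+\infty.
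\]
\item[\(\rm iii)\)] \(A_\mu\leq V_\mu\).
\end{itemize}
\end{theorem}
\begin{proof}
Item iii) is Theorem \ref{thm:tangent}. To prove i), let \(\phi_r\) be the mollification of \(\phi\) at scale \(r\leq1\), with a non-negative test kernel that is positive on the closed unit ball. The functions \(\phi_r\) are locally bounded in \(C^1\), and \(D^2\phi_r(x)\geq c\,r^{-n}D^2\phi(B_r(x))\). By Lemma \ref{lem:cutoff}, the integrals \(\int\chi D^2\phi_r:\d S_\mu\) are bounded for every cut-off function \(\chi\). Fatou's lemma then gives
\[
\liminf_{r\searrow0}\,r^{-n}D^2\phi(B_r(x)):\frac{\d S_\mu}{\d\mu}(x)<+\infty,\quad\text{ for }\mu\text{-a.e.\ }x.
\]
If \(v\in A_\mu(x)\), then \(v\otimes v\) is bounded by a multiple of \((\d S_\mu/\d\mu)(x)\), so i) follows.

Let us prove ii). Let \(N(x)\) be the orthogonal projection onto \(A_\mu(x)^\perp\). Fix \(k\geq1\) and put \(B\coloneqq B_k(0)\). Let \(\mathcal K\subseteq L^2(\mu|_B,\Sym)\) be the convex set of all fields \(D^2\phi-P\), where \(P\in L^2(\mu|_B,\Sym^+)\) and \(\phi\) is a smooth convex function on \(\R^n\) with \(\|\phi\|_{C^1(B)}\leq2^{-k}\). We claim that \(N\) lies in the closure of \(\mathcal K\).

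If not, there is \(a\in L^2(\mu|_B,\Sym)\) with \(\sup_{F\in\mathcal K}\int_Ba:F\,\d\mu<\int_Ba:N\,\d\mu\). It follows that \(a\geq0\), that \(\int_Ba:N\,\d\mu>0\), and that \(\int_Ba:D^2\phi\,\d\mu\leq C\|\phi\|_{C^1(B)}\) for every smooth convex \(\phi\). For a bounded \(\Sym\)-valued function \(F\), let \(m(F)\) be the least \(m\geq0\) with \(F\geq-mI\). Given \(\psi\in C^\infty_c(\R^n)\), we take \(\phi=\psi+m(D^2\psi)|\cdot|^2/2\) and get
\[
\int_Ba:D^2\psi\,\d\mu\leq C'\big(\|\psi\|_\infty+\|\nabla\psi\|_\infty+m(D^2\psi)\big).
\]
The right-hand side is a sublinear function of \((\psi,\nabla\psi,D^2\psi)\in C_0(\R^n,\R\times\R^n\times\Sym)\). By the Hahn--Banach and Riesz theorems, there are finite measures \(h\), \(b\), \(S'\) with
\[
\int_Ba:D^2\psi\,\d\mu=\int\psi\,\d h+\int\nabla\psi\cdot\d b-\int D^2\psi:\d S'.
\]
Here \(S'\geq0\), because \(m\) vanishes on non-negative fields. Thus \(a\mu|_B+S'\) is a diffusion tensor, and Lemma \ref{lem:max} gives \(\im a\subseteq A_\mu\) on \(B\). This contradicts \(\int_Ba:N\,\d\mu>0\), and the claim is proved.

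Hence there are smooth convex functions \(\phi_k\) and fields \(R_k\) with
\[
\|\phi_k\|_{C^1(B_k)}\leq2^{-k},\qquad D^2\phi_k\geq N-R_k\ \ \mu\text{-a.e.\ on }B_k,\qquad\|R_k\|_{L^2(\mu|_{B_k})}\leq2^{-k}.
\]
The series \(\phi_0\coloneqq\sum_k\phi_k\) converges locally uniformly to a convex function. For \(\mu\)-a.e.\ \(x\) we have \(R_k(x)\to0\), and so \(\sum_kv\cdot D^2\phi_k(x)v=+\infty\) for all \(v\notin A_\mu(x)\). Since every \(\phi_k\) is smooth and convex, the lower limits of both quotients in ii) are at least as large as any partial sum of this series.
\end{proof}

\begin{remark}{\rm
The inclusion \(A_\mu\leq V_\mu\) can be strict. Let \(N_k\coloneqq100^{k^2}\) and \(\eps_k\coloneqq10^{-k}/N_k\), and consider the \(C^1\) function \(g(t)\coloneqq\sum_{k\geq1}\eps_k\sin(N_kt)\). Let \(\mu\) be the image of \(\mathcal L^1|_{[0,1]}\) under \(t\mapsto(t,g(t))\). Then \(V_\mu\) is the line spanned by \(\tau\coloneqq(1,g')\), by \cite[Proposition 2.9]{AM16}. We claim that \(A_\mu=\{0\}\).

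Otherwise, some compactly supported diffusion tensor satisfies \(S\geq\lambda\,\tau\otimes\tau\,\mu\), where \(0\leq\lambda\leq1\) and \(\int\lambda\,\d\mu>0\). Let \(g_k\) be the sum of the first \(k-1\) terms of \(g\), and set
\[
\psi_k(x)\coloneqq\sqrt{\eps_k^2+(x_2-g_k(x_1))^2}.
\]
These functions are locally bounded in \(C^1\), and \(D^2\psi_k+N_{k-1}I\geq0\). On the graph of \(g\) we have \(|x_2-g_k(x_1)|\leq2\eps_k\), so that \(\tau\cdot(D^2\psi_k+N_{k-1}I)\tau\geq|g'-g_k'|^2/(12\eps_k)\) there. Lemma \ref{lem:cutoff} therefore gives
\[
\frac1{\eps_k}\int\lambda\,|g'-g_k'|^2\,\d\mu\leq CN_{k-1}.
\]
Since \(|g'-g_k'|\geq10^{-k}(|\cos(N_kt)|-\frac19)\), the Riemann--Lebesgue lemma shows that the left-hand side is at least \(c\,10^{-k}N_k\) for large \(k\), with \(c>0\). This is a contradiction.
\fr}\end{remark}

\end{document}
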